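# Absence of contact for an undamped membrane over a thin viscous layer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Navier–Stokes equations in a periodic channel whose upper wall is an elastic membrane, with neither bending stiffness nor internal damping. We prove that in a thin channel the membrane never reaches the bottom. The initial deformation may be arbitrarily large compared with the depth. Every weak solution stays, for all times, at a distance from the bottom comparable to the mean depth. Its height is described, uniformly in time, by the thin-film equation with cubic mobility. The classical positivity theory does not cover this equation. We treat it with a Lyapunov functional, defined through an auxiliary elliptic problem, which scales like the cube of the $L^3$ norm of the slope.

## 1. Introduction

This paper concerns a viscous incompressible fluid confined between a rigid bottom and a deformable wall, a standard simplified model of flow in a compliant vessel. The question is whether the wall can collapse onto the bottom in finite time. We study it when tension is the only restoring force of the wall.

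For rigid bodies with no-slip conditions, the answer depends on the shape of the body. A disk does not reach a flat wall [16], whereas a body with a $C^{1,a}$ tip, $a<1/2$, may do so [10]. For a deformable wall the shape is unknown, so one must also show that no such tip develops.

For beams and plates, weak solutions exist up to contact [9, 12], and for beams also beyond it [8]. Grandmont and Hillairet [13] proved that a beam with bending stiffness $\alpha>0$ and damping $\gamma>0$ never touches the bottom, and asked whether these two assumptions can be dropped. Liu [20] recently removed the damping; see also [22]. Conditional results in three dimensions are given in [6], and contact under slip conditions is obtained in [23]. Both [13] and [20] need the $H^2$ bound on the height that bending provides. For the membrane, $\alpha=\gamma=0$, strong solutions exist locally in time [14], but the energy controls the height only in $H^1$.

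The difficulty is already present in the lubrication limit, which for the membrane is the case $n=3$ of the thin-film equation
$$\partial_\tau b+\partial_x(b^n\partial_x^3b)=0.$$
Positivity is preserved for $n\ge4$ by Bernis and Friedman [3], and for $n\ge7/2$ by [4, 2, 5]. Rupture occurs for $0<n<1$ [24]; see [18] for conjectures on the critical exponent. Lubrication limits have been justified for Hele-Shaw flow [11], for capillary Stokes flow while the limit profile stays positive [15], and for beams [7].

We prove a no-contact theorem for the Navier–Stokes–membrane system in thin channels, for deformations of any relative size. We first obtain a lower bound for the reduced equation that is uniform over bounded sets of data. We then transfer it to the coupled system by compactness and iterate in time.

## 2. General setting, main result and formal argument

Let $\mathbb T=\mathbb R/\mathbb Z$. Integrals without a domain are over $\mathbb T$, and $\|\cdot\|_q$ is the norm of $L^q(\mathbb T)$. The fluid occupies
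$$\mathcal F(t)=\{(x,y):x\in\mathbb T,\ 0<y<h(x,t)\}.$$
With $\sigma=\mu(\nabla u+\nabla u^\top)-p\,\mathrm I$, the system reads
$$\rho_f(\partial_tu+u\cdot\nabla u)-\operatorname{div}\sigma=fe_1,\qquad \operatorname{div}u=0\quad\text{in }\mathcal F(t),\tag{1}$$
$$\rho_sh_{tt}-\beta h_{xx}+\alpha h_{xxxx}-\gamma h_{txx}=-e_2\cdot\sigma|_{y=h}(e_2-h_xe_1),\tag{2}$$
$$u|_{y=0}=0,\qquad u|_{y=h}=h_te_2.\tag{3}$$
The constants $\rho_f,\rho_s,\mu,\beta>0$ are fixed, and $\alpha,\gamma\ge0$. The mean of the force $f(x,t)$ is a driving pressure gradient, and its mean-free part is equivalent to a load on the wall. The energy is
$$\mathcal E=\frac{\rho_f}2\int_{\mathcal F(t)}|u|^2+\frac12\int\left(\rho_sh_t^2+\beta h_x^2+\alpha h_{xx}^2\right).$$
We write $h^0$ and $\mathcal E^0$ for the initial height and energy.

**Definition.** A *weak solution* on $[0,T^*)$ is a pair $(h,u)$ with the following properties.

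1. The height is continuous and positive, with $h(\cdot,0)=h^0$. On compact time intervals, $h\in L^\infty H^1\cap W^{1,\infty}L^2$, $u\in L^\infty L^2$ and $\nabla u\in L^2L^2$.
2. The field $u$ is divergence free, (3) holds on almost every vertical segment, and $h_t+\partial_x\int_0^hu_1\,dy=0$.
3. Let $w$ and $d$ be smooth and compactly supported in $t\in(0,T^*)$. Suppose that $\operatorname{div}w=0$, that $w=0$ near $y=0$, and that $w=d(x,t)e_2$ near the graph of $h$. Then
$$\iint_{\mathcal F(t)}\big[\mu\nabla u:\nabla w-\rho_fu\cdot(w_t+u\cdot\nabla w)-fw_1\big]+\iint\big[h_x(\beta d_x-\alpha d_{xxx}-\gamma d_{tx})-\rho_sh_td_t\big]=0.\tag{4}$$
4. For almost every $t$,
$$\mathcal E(t)+\mu\int_0^t\!\!\int_{\mathcal F}|\nabla u|^2\le\mathcal E^0+\int_0^t\!\!\int_{\mathcal F}fu_1.$$

Because the wall moves vertically, the viscous term can be written with full gradients, as in [9, 13]. Strong solutions and the usual finite-energy weak solutions have these properties.

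### 2.1. Main result

Let $\varepsilon$ denote the mean depth. We set
$$T_\varepsilon=\frac{12\mu}{\beta\varepsilon^3},\qquad f(x,t)=\beta\varepsilon\,g(x,t/T_\varepsilon),\qquad g\in C^\infty(\mathbb T\times[0,\infty)).$$
The reduced equation is
$$b_\tau+J_x=0,\qquad J=b^3(b_{xxx}+g).\tag{5}$$
A *positive solution* of (5) is a continuous positive distributional solution that lies in $L^\infty H^1\cap L^2H^3$ on compact time intervals. For $M\ge2$, let
$$\mathcal K_M=\Big\{b\in H^1(\mathbb T):\ \int b=1,\ \ b\ge 1/M,\ \ \|b_x\|_2\le M\Big\}.$$

**Theorem 1.** *Let $M\ge2$ and $0<T<\infty$. If $g=0$, the value $T=\infty$ is also allowed. There is $c=c(M,g,T)>0$, and for every $\delta>0$ there is $\varepsilon_0>0$, with the following property. Assume that*
$$0<\varepsilon\le\varepsilon_0,\qquad 0\le\alpha\le\varepsilon_0,\qquad 0\le\gamma\le M,$$
$$\int h^0=\varepsilon,\qquad h^0\ge\frac\varepsilon M,\qquad \mathcal E^0\le\frac\beta2M^2\varepsilon^2.$$
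*Then every weak solution on $[0,T^*)$ satisfies*
$$h(x,t)\ge c\,\varepsilon,\qquad \Big|\frac{h(x,t)}\varepsilon-b\Big(x,\frac t{T_\varepsilon}\Big)\Big|\le\delta\qquad\text{for }t<\min(T^*,TT_\varepsilon).$$
*Here $b$ is the positive solution of (5) with initial value $h^0/\varepsilon$.*

Weak solutions exist up to contact also when $\alpha=\gamma=0$ [13, Section 2.1]. For the unforced membrane with the data of Theorem 1, they are therefore global. The theorem also shows that, in this regime, the gap of the solutions of [13, 20] does not shrink as $\alpha,\gamma\to0$.

The energy alone excludes contact only for $M^2<12$, the value attained by the profile $6x(1-x)$. In Theorem 1, $M$ is arbitrary. The channel must be thin, however, and **the question of [13] remains open for membranes at arbitrary aspect ratio**. We make no claim about uniqueness or regularity of the weak solutions.

The proof rests on the following statement.

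**Theorem 2.** *Let $M,g,T$ be as in Theorem 1. For every $b^0\in\mathcal K_M$, equation (5) has a unique global positive solution, and $b\ge c_0(M,g,T)>0$ on $[0,T)$. If $g=0$, then*
$$|b-1|\le Me^{-c_0^3\tau},$$
*and for smooth $b^0$,*
$$\int\frac{|b_x|}{b}(\tau)\le\sqrt6\,\|b^0_x\|_3\,\|1/b^0\|_{3/2}\qquad\text{for all }\tau\ge0.\tag{6}$$

### 2.2. Formal argument

Take $g=0$. The multiplier of [13] bounds $\int b^{-1}$, and the strongest entropy of [4, 2] bounds $\int b^{-3/2}$. Together with the $H^1$ bound, these still allow cusps $|x|^a$ with $1/2<a<2/3$. Since
$$\int|b_x|/b\le\|b_x\|_3\,\|1/b\|_{3/2},$$
a bound on the slope in $L^3$ would exclude them.

To find a substitute for such a bound, introduce
$$\theta=\tfrac12b_x^2-bb_{xx},\qquad \theta_x=-bb_{xxx},\qquad\int\theta=\tfrac32\int b_x^2.$$
The function $\theta$ is constant on parabolas, which are the profiles carrying no flux. This suggests the functional $\int\theta_+^{3/2}$, but a fourth-order flow does not respect the truncation. We therefore write it as a Legendre transform and penalize oscillations of the dual variable:
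$$\Lambda(b)=\sup_{\varphi\in H^1(\mathbb T)}I(b,\varphi),\qquad I(b,\varphi)=\int\Big(\theta\varphi^2-b^2\varphi_x^2-\tfrac13\varphi^6\Big).\tag{7}$$
We shall prove that $\Lambda$ is nonincreasing and can replace $\|b_x\|_3^3$ in the inequality above.

Optimizing over a weight is in the spirit of Perelman's functionals [21]. Thin-film energies with prescribed weights were studied by Laugesen [19]. The reduction of a dissipation inequality to a polynomial one follows the approach of [19, 17].

Section 3 contains the preliminary lemmas. Theorems 2 and 1 are proved in Sections 4 and 5. The polynomial inequality is verified in the appendix.

## 3. Local-in-time solutions and technical lemmas

### 3.1. Local-in-time solutions of the reduced equation

We begin with an estimate from [3].

**Lemma 3.** *Suppose that $b_\tau+J_x=0$, $\sup_\tau\|b_x\|_2\le K$ and $\|J\|_{L^2L^2}\le K$. Then*
$$|b(x,\tau)-b(x',\tau')|\le CK\big(|x-x'|^{1/2}+|\tau-\tau'|^{1/8}\big).$$

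*Proof.* The bound in $x$ follows from the Cauchy–Schwarz inequality. Mollifying in $x$ at scale $r$ bounds the time increment by $CK(r^{1/2}+r^{-3/2}|\tau-\tau'|^{1/2})$. Take $r=|\tau-\tau'|^{1/4}$. ∎

**Lemma 4.** *A positive solution of (5) is determined by its initial value. Smooth positive data give a smooth positive solution on a maximal interval $[0,\tau^*)$. If $\tau^*<\infty$, this solution cannot both be bounded away from zero and lie in $L^\infty(0,\tau^*;H^1)\cap L^2(0,\tau^*;H^3)$.*

*Proof.* The difference $v=b-\tilde b$ of two solutions has zero mean and belongs to $L^2H^3\cap H^1H^{-1}$. Hence
$$\frac12\frac d{d\tau}\|v_x\|_2^2=-\int b^3v_{xxx}^2-\int(b^3-\tilde b^3)(\tilde b_{xxx}+g)v_{xxx}\le C\|\tilde b_{xxx}+g\|_2^2\,\|v_x\|_2^2.$$
Gronwall's lemma gives uniqueness.

By the standard theory of quasilinear parabolic equations [1], smooth positive solutions exist locally and continue while $\|b\|_{H^2}+\|1/b\|_\infty$ is bounded. Under the bounds in the statement, testing (5) with $b_{xxxx}$ gives
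$$\frac d{d\tau}\|b_{xx}\|_2^2\le C\big(1+\|b_{xxx}\|_2^2\,\|b_{xx}\|_2^2\big).$$
So the $H^2$ norm stays bounded and the solution continues. ∎

### 3.2. Elliptic estimate

Fix a smooth positive function $b$. If $b$ is constant, then $\Lambda(b)=0$ and the maximizer is $\varphi=0$.

Otherwise $\int\theta>0$, and testing with small constants shows that $\Lambda(b)>0$. The direct method gives a nonnegative maximizer $\varphi\not\equiv0$. It solves
$$(b^2\varphi_x)_x+\theta\varphi=\varphi^5.\tag{8}$$
It is smooth, and it is positive by uniqueness for ordinary differential equations. Set
$$D=b\,\partial_x,\qquad N=\varphi^2,\qquad m=b_x,\qquad z=\frac{D\varphi}{\varphi},\qquad e=N^2-\theta.$$
The definitions and (8) give
$$DN=2zN,\quad Dz=e-z^2-mz,\quad Dm=\tfrac12m^2-N^2+e,\quad De=4zN^2-D\theta.\tag{9}$$

We normalize these quantities by $N$:
$$X=\frac zN,\qquad S=\frac{m-z}N,\qquad Y=\frac e{N^2}-SX,\qquad V=\frac{D\theta}{N^3}.$$
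A dot will denote the derivation $N^{-1}D$, and we set $d\nu=N\,dx/b$. Thus $\int\dot F\,d\nu=0$ for every periodic $F$. Substitution in (9) yields
$$\begin{aligned}
\dot N&=2XN,&\dot S&=\tfrac12S^2+\tfrac52X^2-1,\\
\dot X&=Y-4X^2,\qquad&\dot Y&=-V+\big(5-\tfrac12S^2\big)X-\tfrac52X^3-(4X+S)Y.
\end{aligned}\tag{10}$$

**Lemma 5.** *We have $S^2\le2$. Moreover,*
$$\Lambda(b)=\tfrac23\|N\|_3^3,\qquad\|N\|_3\le\sqrt{5/2}\,\|b_x\|_3,\qquad\int\frac{|b_x|}b\le\sqrt{12/5}\,\|N\|_3\,\|1/b\|_{3/2}.$$

*Proof.* At an extremum of $S$ we have $\dot S=0$, so $S^2\le2$ there by (10). The bound therefore holds everywhere.

Multiplying (8) by $\varphi$ gives $\Lambda=\frac23\int N^3$. An integration by parts in (7) also gives
$$\Lambda=\int\Big[N\big(\tfrac32m^2+2mz-z^2\big)-\tfrac13N^3\Big]\le\int\Big[\tfrac52Nm^2-\tfrac13N^3\Big].$$
Thus $\int N^3\le\frac52\int Nm^2$, and Hölder's inequality yields the bound on $\|N\|_3$.

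Integrating the equation for $S$ gives $\int(\frac12S^2+\frac52X^2)\,d\nu=\nu(\mathbb T)$. Since $(S+X)^2\le\frac{12}5(\frac12S^2+\frac52X^2)$, we obtain
$$\int\frac{|b_x|}b=\int|S+X|\,d\nu\le\sqrt{12/5}\;\nu(\mathbb T)=\sqrt{12/5}\int\frac Nb.$$
Hölder's inequality concludes the proof. ∎

## 4. Proof of Theorem 2

We first take $b^0\in\mathcal K_M$ smooth and estimate the maximal smooth solution on $[0,\min(T,\tau^*))$. Constants depend only on $M,g,T$. When $g=0$, they depend only on $M$.

### 4.1. Energy estimate

The mean of $b$ remains equal to one, so $\int b^3\le\|b\|_\infty^2\le(1+\|b_x\|_2)^2$. We have
$$\frac12\frac d{d\tau}\|b_x\|_2^2+\int\frac{J^2}{b^3}=\int gJ\le\frac12\int\frac{J^2}{b^3}+\frac12\int g^2b^3.\tag{11}$$
Gronwall's lemma gives
$$\sup_\tau\|b\|_{H^1}^2+\iint\frac{J^2}{b^3}+\iint J^2\le C.\tag{12}$$

We also need the entropy of [4, 2]. Observe that
$$(b^{-3/2}b_x)_x=-b^{-5/2}(\theta+b_x^2),\qquad (b^{-3/2}b_x^3)_x=-3b^{-5/2}\theta b_x^2.$$
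Using these identities and $\theta_x=-bb_{xxx}$, we find
$$\frac d{d\tau}\int b^{-3/2}=\frac{15}4\int b^{-1/2}b_x(b_{xxx}+g)=-\frac{15}4\int b^{-5/2}\theta^2-\frac{15}2\int b^{1/2}g_x.\tag{13}$$

### 4.2. Slope estimate

**Proposition 6.** *The function $\tau\mapsto\Lambda(b(\tau))$ is locally Lipschitz. There is a universal constant $C$ such that, almost everywhere,*
$$\frac{d\Lambda}{d\tau}\le C\|g\|_\infty^2\|b\|_\infty^3\,\Lambda^{1/3}.$$
*In particular, $\Lambda$ is nonincreasing when $g=0$.*

*Proof.* **Step 1: differentiation of the supremum.** On compact time intervals the maximizers in (7) are bounded in $H^1$. Hence $\Lambda$ is locally a supremum of uniformly Lipschitz functions.

Let $\tau$ be a point of differentiability, and let $\varphi$ be a nonnegative maximizer at that time. The function $\Lambda(b(\cdot))-I(b(\cdot),\varphi)$ has a minimum at $\tau$. We may therefore differentiate (7) with $\varphi$ fixed. If $b(\tau)$ is constant, the result is zero. Otherwise,
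$$\frac{d\Lambda}{d\tau}=\int Gb_\tau=\int G_xJ,\qquad -G=(bN)_{xx}+(b_xN)_x+b_{xx}N+2b\varphi_x^2.$$

**Step 2: computation of $G_x$.** By (9),
$$-bG=D^2N+2m\,DN+3N\,Dm+2Nz^2=NZ,\qquad Z=2e+4z^2+2mz+3Dm.$$
Consequently $-b^2G_x=N\,[DZ+(2z-m)Z]$. Since $D^2m=m\,Dm-D\theta$, we have
$$DZ=8zN^2-5D\theta+(8z+2m)(e-z^2-mz)+(2z+3m)Dm.$$
Adding $(2z-m)Z$, and then substituting for $Dm$ from (9), gives
$$\begin{aligned}DZ+(2z-m)Z&=8zN^2-5D\theta+12ze+8z\,Dm-4m^2z-10mz^2\\&=-5\,(D\theta-4ze+2mz^2).\end{aligned}$$
In the normalized variables, this reads
$$b^2G_x=5N^4(V-R),\qquad R=4XY+2SX^2-2X^3.$$
As $J=-bN^3V+b^3g$, we obtain
$$\frac{d\Lambda}{d\tau}=-5\int N^6V(V-R)\,d\nu+5\int N^4(V-R)\,bg\,dx.\tag{14}$$

**Step 3: the sign of the dissipation.** Lemma 8 in the appendix provides a polynomial $\Psi(S,X,Y)$ and a universal $\kappa>0$ such that
$$V(V-R)+\dot\Psi+12X\Psi\ge\kappa(V-R)^2\qquad\text{whenever }S^2\le2.$$
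The condition $S^2\le2$ holds by Lemma 5. Moreover, $N^6(\dot\Psi+12X\Psi)$ is the dot derivative of $N^6\Psi$, so its integral against $d\nu$ vanishes.

Put $\mathcal D=\int N^6(V-R)^2\,d\nu$. By (14) and the Cauchy–Schwarz inequality,
$$\frac{d\Lambda}{d\tau}\le-5\kappa\mathcal D+5\mathcal D^{1/2}\Big(\int Nb^3g^2\Big)^{1/2}\le C\int Nb^3g^2.$$
Finally, $\int N\le\|N\|_3=(3\Lambda/2)^{1/3}$. ∎

### 4.3. Distance estimate

By (12) and Lemmas 3 and 4, there is $\tau_0\in(0,T)$, independent of $b^0$, such that the solution exists and satisfies $b\ge1/(2M)$ on $[0,\tau_0]$. Then (12) bounds $\int_0^{\tau_0}\|b_{xxx}\|_2^2$. At some time $\tau_1\le\tau_0$ we therefore have
$$\|b_x(\tau_1)\|_3+\|1/b(\tau_1)\|_{3/2}\le C.$$
From that time on, Proposition 6 bounds $\Lambda$, and (13) bounds $\|1/b\|_{3/2}$. Lemma 5 gives
$$2\log\frac{\max b}{\min b}\le\int\frac{|b_x|}b\le C.$$
Since $\max b\ge1$, it follows that $b\ge c_0$. By (12) and Lemma 4, and because $T$ is arbitrary, the solution is global.

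If $g=0$, both $\|N\|_3$ and $\|1/b\|_{3/2}$ are nonincreasing from time zero, and Lemma 5 gives (6). Moreover, (11) and Poincaré's inequality give $\|b_x\|_2\le Me^{-c_0^3\tau}$, which bounds $|b-1|$.

For general $b^0\in\mathcal K_M$, note that mollification preserves $\mathcal K_M$. By the bounds above and Lemma 3, a subsequence of the approximate solutions converges locally uniformly, and weakly in $L^2_{\rm loc}H^3$. The limit is a positive solution with the same lower bound and decay estimate. It is unique by Lemma 4. ∎

## 5. Proof of Theorem 1

### 5.1. Energy estimate

Define
$$b_\varepsilon(x,\tau)=\frac{h(x,T_\varepsilon\tau)}\varepsilon,\qquad U_\varepsilon(x,\xi,\tau)=T_\varepsilon\,u_1(x,\varepsilon\xi,T_\varepsilon\tau),\qquad J_\varepsilon=\int_0^\infty U_\varepsilon\,d\xi,$$
where $U_\varepsilon$ is extended by zero for $\xi>b_\varepsilon$. Then $\partial_\tau b_\varepsilon+\partial_xJ_\varepsilon=0$. By (3), $U_\varepsilon$ vanishes at $\xi=0$ and at $\xi=b_\varepsilon$, so
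$$J_\varepsilon^2=\Big|\int_0^{b_\varepsilon}\Big(\xi-\frac{b_\varepsilon}2\Big)\partial_\xi U_\varepsilon\,d\xi\Big|^2\le\frac{b_\varepsilon^3}{12}\int_0^\infty|\partial_\xi U_\varepsilon|^2\,d\xi.$$
Let $E(\tau)$ and $H(\tau)$ be the energy and the accumulated fluid dissipation at time $T_\varepsilon\tau$, both divided by $\beta\varepsilon^2$. The choice of $T_\varepsilon$ gives
$$E\ge\tfrac12\|\partial_xb_\varepsilon\|_2^2,\qquad H\ge\frac1{12}\iiint|\partial_\xi U_\varepsilon|^2\ge\iint\frac{J_\varepsilon^2}{b_\varepsilon^3}.$$
The energy inequality becomes $E+H\le M^2/2+\iint gJ_\varepsilon$. Arguing as in (11), we obtain
$$E\le K,\qquad H\le K,\tag{15}$$
with $K=K(M,g,T)$. If $g=0$, we may take $K=M^2/2$ for all times.

### 5.2. Distance estimate on bounded intervals

**Proposition 7.** *Let $T<\infty$ and $K,\delta>0$. There is $\varepsilon_0>0$ with the following property. Let $\varepsilon,\alpha\le\varepsilon_0$ and $\gamma\le M$. Suppose that $(h,u)$ has properties 1–3 of the definition and satisfies (15) for $0\le\tau<\bar\tau$, where $\bar\tau\le T$. If $b_\varepsilon(0)\in\mathcal K_M$ and $b$ is the positive solution of (5) with the same initial value, then $|b_\varepsilon-b|<\delta$ on $[0,\bar\tau)$.*

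*Proof.* We may assume that $\delta\le c_0/2$. Suppose the assertion fails along a sequence with $\varepsilon,\alpha\to0$. Let $b^\varepsilon$ be the corresponding solutions of (5), and let $\tau_\varepsilon$ be the first time at which $\|b_\varepsilon-b^\varepsilon\|_\infty=\delta$. Up to that time, both functions are at least $c_0/2$.

**Step 1: compactness.** By (12), (15) and Lemma 3, both sequences are uniformly Hölder continuous. Freeze them after time $\tau_\varepsilon$. Along a subsequence, $\tau_\varepsilon\to\tau_\infty>0$, and $b_\varepsilon\to\tilde b$, $b^\varepsilon\to b$ uniformly. The limits satisfy
$$\tilde b(0)=b(0),\qquad\|\tilde b(\tau_\infty)-b(\tau_\infty)\|_\infty=\delta.\tag{16}$$
As in Section 4.3, $b$ is a positive solution on $[0,\tau_\infty]$.

We may also assume that $U_\varepsilon\rightharpoonup U$ and $\partial_\xi U_\varepsilon\rightharpoonup\partial_\xi U$ in $L^2$. The limit $U$ vanishes at $\xi=0$ and for $\xi\ge\tilde b$. The flux $\tilde J=\int U\,d\xi$ belongs to $L^2$, and $\tilde b_\tau+\tilde J_x=0$.

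**Step 2: the test functions.** We adapt the lifting used in [13]. Choose smooth functions $F$, $k$ and $\chi$ such that:

- $F$ is compactly supported in $\mathbb T\times(0,\tau_\infty)$;
- $0<k<\tilde b$ on $\mathbb T\times[0,\tau_\infty]$;
- $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$.

Put $\psi(x,\xi,\tau)=F\,\chi(\xi/k)$ and
$$w=(\psi_\xi,-\varepsilon\psi_x)(x,y/\varepsilon,t/T_\varepsilon),\qquad d=-\varepsilon F_x(x,t/T_\varepsilon).$$
For small $\varepsilon$ we have $k<b_\varepsilon$, so this pair is admissible in (4). The three leading terms are
$$\mu\iint_{\mathcal F}\partial_yu_1\,\partial_yw_1=\frac\mu\varepsilon\iiint\partial_\xi U_\varepsilon\,\psi_{\xi\xi},$$
$$\beta\iint h_xd_x=-\frac{12\mu}\varepsilon\iint\partial_xb_\varepsilon\,F_{xx},\qquad\iint_{\mathcal F}fw_1=\frac{12\mu}\varepsilon\iint gF.$$

We check that all other terms are $o(1/\varepsilon)$. The space-time fluid region has volume $O(\varepsilon T_\varepsilon)=O(\varepsilon^{-2})$. On it, (15) and the vertical Poincaré inequality give
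$$\|\nabla u\|_{L^2}=O(\varepsilon),\qquad\|u\|_{L^2}=O(\varepsilon^2).$$

- The entries of $\nabla w$ other than $\partial_yw_1$ are bounded. The remaining viscous terms are therefore $O(1)$.
- We have $|w_t|\le C\varepsilon^3$ and $|\nabla w|\le C/\varepsilon$. The two fluid inertia terms are $O(\varepsilon^4)$ and $O(\varepsilon^3)$.
- We have $\|h_t\|_2+\|h_x\|_2=O(\varepsilon)$. The wall inertia and damping terms are $O(\varepsilon^2)$, and the bending term is $O(\alpha/\varepsilon)$.

Multiplying (4) by $\varepsilon/\mu$ and passing to the limit, we obtain
$$\iiint\partial_\xi U\;Fk^{-2}\chi''(\xi/k)=12\iint\big(\tilde b_xF_{xx}+gF\big).\tag{17}$$

**Step 3: identification of the flux.** Let $\chi_0(r)=3r^2-2r^3$ on $[0,1]$, extended by $1$. In (17) we may let $\chi''\to\chi_0''$ in $L^2$, and then $k\to\tilde b$ uniformly.

Now $\chi_0'''=-12$ on $(0,1)$, and $U$ vanishes at $\xi=0$ and $\xi=\tilde b$. After an integration by parts in $\xi$, the left side of (17) becomes $12\iint F\tilde J/\tilde b^3$. Hence
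$$\tilde b_{xxx}+g=\tilde J/\tilde b^3\in L^2.$$
So $\tilde b$ is a positive solution of (5) on $[0,\tau_\infty]$. Lemma 4 gives $\tilde b=b$, which contradicts (16). ∎

### 5.3. Conclusion

For $T<\infty$, Theorem 1 follows from (15), Theorem 2 and Proposition 7, with $c=c_0/2$.

It remains to treat $g=0$ and $T=\infty$. Fix $\delta'\le\min(\delta/3,\,c_0/4)$. By Theorem 2 there is $T_1$ such that every solution of (5) starting in $\mathcal K_M$ satisfies $|b-1|\le\delta'$ for $\tau\ge T_1$. Take $\varepsilon_0$ from Proposition 7, with horizon $2T_1$, constant $K=M^2/2$ and tolerance $\delta'$.

Properties 1–3 and the bounds (15) persist under forward translations in time. By weak continuity, $\|\partial_xb_\varepsilon\|_2\le M$ at every time. Thus, if $b_\varepsilon(jT_1)\in\mathcal K_M$, we may apply Proposition 7 from time $jT_1$. It gives
$$|b_\varepsilon-1|\le2\delta'\le\tfrac12\qquad\text{on }[(j+1)T_1,(j+2)T_1),$$
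as long as the solution exists. In particular $b_\varepsilon((j+1)T_1)\in\mathcal K_M$, because $M\ge2$. By induction, this estimate holds for all $\tau\ge T_1$.

On $[0,T_1]$, the first application of Proposition 7 gives $|b_\varepsilon-b|\le\delta'$. Altogether, $|b_\varepsilon-b|\le3\delta'\le\delta$ and $b_\varepsilon\ge c_0/2$ on the whole interval of existence. ∎

## Appendix A. Technical details for the slope estimate

Let $R=4XY+2SX^2-2X^3$ and $\Psi=SY^2+BY+P$, where
$$B=8X+\tfrac23X^3,\qquad P=\big(3S+\tfrac12S^3\big)X^2+\tfrac23(S^2-8)X^3+\tfrac{25}{12}SX^4.$$
The derivative $\dot\Psi$ is computed from (10).

**Lemma 8.** *There is $\kappa>0$ such that, for all real $V,X,Y$ and all $S$ with $S^2\le2$,*
$$Q:=V(V-R)+\dot\Psi+12X\Psi\ge\kappa(V-R)^2.$$

*Proof.* Set
$$A=\big(5-\tfrac12S^2\big)X-\tfrac52X^3,\qquad\Phi_0=4X+SX^2-\tfrac23X^3,$$
$$\Phi=\tfrac12(R+\Psi_Y)=(2X+S)Y+\Phi_0.$$
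The terms of $Q$ containing $V$ are $V^2-2V\Phi$. Hence $Q-(V-\Phi)^2$ does not depend on $V$, and it is quadratic in $Y$.

Its coefficient of $Y^2$ is
$$\dot S+B_X-2S(4X+S)+12SX-(2X+S)^2=7-\tfrac52S^2+\tfrac12X^2.$$
Its coefficient of $Y$ is
$$P_X-4X^2B_X+2SA+(8X-S)B-2(2X+S)\Phi_0=0.$$
Its constant term is the sum of four expressions, whose coefficients are listed below.

| | $X^2$ | $X^3$ | $X^4$ | $X^5$ | $X^6$ |
|---|---|---|---|---|---|
| $P_S\dot S$ | $\frac34S^4-3$ | $\frac23S^3-\frac43S$ | $\frac{65}{12}+\frac{115}{24}S^2$ | $\frac{10}3S$ | $\frac{125}{24}$ |
| $12XP-4X^2P_X$ | $0$ | $12S+2S^3$ | $0$ | $-\frac{25}3S$ | $0$ |
| $AB$ | $40-4S^2$ | $0$ | $-\frac{50}3-\frac13S^2$ | $0$ | $-\frac53$ |
| $-\Phi_0^2$ | $-16$ | $-8S$ | $\frac{16}3-S^2$ | $\frac43S$ | $-\frac49$ |

We have thus obtained the identity
$$Q=(V-\Phi)^2+\big(7-\tfrac52S^2+\tfrac12X^2\big)Y^2+X^2q,$$
where
$$q=21-4S^2+\tfrac34S^4+\tfrac83(1+S^2)SX+\big(\tfrac{83}{24}S^2-\tfrac{71}{12}\big)X^2-\tfrac{11}3SX^3+\tfrac{223}{72}X^4.$$

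For $S^2\le2$ we have $21-4S^2+\frac34S^4\ge16$. The two terms of $q$ that are odd in $X$ have opposite signs, so at most one of them is negative.

- If $SX\ge0$, we use $\frac{11}3SX^3\le\frac{83}{24}S^2X^2+X^4$.
- If $SX<0$, we use $\frac83(1+S^2)|SX|\le8|SX|\le5+\frac{83}{24}S^2X^2$.

In both cases $q\ge11-6X^2+2X^4\ge2+X^4$. Therefore
$$Q\ge(V-\Phi)^2+\big(2+\tfrac12X^2\big)Y^2+2X^2+X^6.$$
Since
$$V-R=(V-\Phi)+(S-2X)Y+4X-SX^2+\tfrac43X^3,$$
this lower bound dominates a positive multiple of $(V-R)^2$. ∎
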